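# An explicit bound for the number of limit cycles of a generic polynomial vector field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the total number of limit cycles of a planar polynomial vector field of any degree $n$ in terms of two algebraic quantities. If the singular points on the Poincaré sphere are $\varepsilon$-hyperbolic and the saddles are $\sigma$-distant from resonances, there are at most $\exp\big((n/\varepsilon)^{Cn^2}/\sigma\big)$ limit cycles, where $C$ is an absolute constant. The hypotheses hold outside an algebraic hypersurface in the space of coefficients. The cycles may pass arbitrarily close to saddles, to polycycles and to infinity.

## 1. Introduction and statement of the main result

The second part of Hilbert's 16th problem asks for an upper bound on the number of limit cycles of a planar polynomial vector field of degree $n$. Each field has finitely many, by Écalle [Ec] and Ilyashenko [I2]. The recent manuscript [O] gives a bound that depends only on $n$, but it is ineffective.

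Explicit bounds are known for the infinitesimal problem [BNY, DLS] and for some restricted versions, in which the bound may depend on further parameters. Ilyashenko and Panov [IP] treated Liénard equations of odd degree with bounded coefficients. Ilyashenko and Llibre [IL] treated quadratic fields that are distant from centers and from singular fields, counting only the cycles that stay away from infinity and from the other singular points. In both works the cycles counted cannot approach a polycycle.

Near polycycles the known bounds are local. Mourtada [Mo] proved that generic hyperbolic polycycles have finite cyclicity. He deduced that the number of limit cycles is locally bounded on an open dense set of fields of degree $n$. See also [Ka, Dk]. These results give no value for the total number of cycles of a given field.

Here we solve a restricted version of the problem in every degree, with no restriction on the cycles. As far as we know, no explicit bound on an open dense set of fields has been published, even for $n=2$.

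### 1.1. Normalized vector fields

Let $v=(v_1,v_2)$ have degree $n\ge2$. For $X\in\mathbb R^3$ put
$$A(X)=X_3^n\,(v_1,v_2,0)(X_1/X_3,X_2/X_3),\qquad V(X)=A(X)-\langle A(X),X\rangle X .$$
The field $V$ is tangent to the unit sphere $\mathbb S^2$. Central projection sends its orbits in the open upper hemisphere to those of $v$, and the equator is invariant. The antipodal map sends $V$ to $(-1)^{n-1}V$. We call $v$ *normalized* if $\max_{\mathbb S^2}|A|=1$.

### 1.2. $\varepsilon$-hyperbolic vector fields

Let $DV$ be the covariant derivative of $V$. A singular point with $\det DV>0$ is an *antisaddle*.

**Definition 1.** A normalized field is *$\varepsilon$-hyperbolic* if $|V|+|\det DV|\ge\varepsilon$ on $\mathbb S^2$ and $|\operatorname{tr}DV|\ge\varepsilon$ at every antisaddle.

### 1.3. Resonances

For a saddle $p$ with eigenvalues $\lambda_-<0<\lambda_+$, let $\alpha(p)=|\lambda_-|/\lambda_+$. A *weight* is a nonzero function $e$ from the saddles of the closed upper hemisphere to $\{0,1,2\}$, with $e\le1$ on the equator.

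A weight is *trivial* if $n$ is even, $e$ is supported on the equator, and $e(-p)=e(p)$ there. Since $\alpha(-p)=1/\alpha(p)$ for even $n$, a trivial weight always has $\prod\alpha(p)^{e(p)}=1$.

**Definition 2.** The field is *$\sigma$-distant from resonances* if
$$\Big|\sum_p e(p)\log\alpha(p)\Big|\ge\sigma\quad\text{for every nontrivial weight } e .$$

### 1.4. Main result

**Theorem 3 (Main Theorem).** *There is an effectively computable absolute constant $C$ with the following property. Let $n\ge2$ and $\varepsilon,\sigma\in(0,1)$. A normalized field of degree $n$ that is $\varepsilon$-hyperbolic and $\sigma$-distant from resonances has at most*
$$\exp\Big(\frac{(n/\varepsilon)^{Cn^2}}{\sigma}\Big)$$
*closed orbits in the plane.*

Both hypotheses can be checked from the coefficients without integrating the field. They allow multiple limit cycles and saddle connections. They are also generic.

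**Corollary 4.** *For each $n\ge2$ one can compute a nonzero integer polynomial $\mathcal R_n$ in the coefficients, and a number $c_n$, such that the following holds. If $\mathcal R_n(v)\ne0$, then Theorem 3 applies to the normalization of $v$ for some $\varepsilon,\sigma>0$. If moreover the coefficients of $v$ are integers of modulus at most $H$, where $H\ge2$, then $v$ has at most $\exp(H^{c_n})$ limit cycles.*

The bound is surely far from sharp. It tends to infinity at degenerate and resonant fields, so it gives no value for the Hilbert number $H(n)$. It also does not contain the theorem of [IL], which permits resonant and degenerate points away from the cycles counted.

### 1.5. The method

As in [IP, IL], many zeros force the displacement function to be extremely small, and we exclude this by a lower estimate. The estimate comes from spreading the smallness across the phase portrait until it contradicts the behaviour at a singular point. There are three steps.

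- We continue the Poincaré map to complex discs whose number is controlled by a weighted area (Section 2).
- This area diverges at saddles. We bound it by comparing the widths of the bands between nearly closed orbits (Section 3). This is a quantitative relative of Cherkas' stability criterion [Ch].
- The trivial resonance cannot be removed by genericity. It occurs for the hemicycles studied in [MV], and Section 5 treats it separately.

Section 5 uses Ilyashenko's idea [I1] of combining the complex extension of Dulac maps with the Phragmén–Lindelöf principle. Its expansion in the splitting parameters is close in spirit to [EMR].

**Constants.** The letters $C,c$ denote positive absolute constants. We write $Q$ for a quantity $(n/\varepsilon)^C$ and $\Lambda$ for a quantity $(n/\varepsilon)^{Cn^2}$. All of these are effective, and may change from line to line unless they carry a subscript.

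## 2. Orbits and their Poincaré maps

### 2.1. Boxes and sections

By Banach's theorem on symmetric multilinear forms, $|A(X+z)|\le(1+2|z|)^n$ for $X\in\mathbb S^2$ and $z\in\mathbb C^3$. So $|V|\le C$ in the complex $1/n$-neighborhood of the sphere.

Apply the inverse function theorem on the sphere and on the equator. It shows that the singular points are at mutual distance at least $1/Q$, that the finite ones are at distance at least $1/Q$ from the equator, and that
$$|V(p)|\ge \operatorname{dist}(p,\operatorname{Sing}V)/Q .$$
The real parts of all eigenvalues have modulus in $[1/Q,Q]$. There are at most $n^2$ singular points in the open upper hemisphere and at most $2n+2$ on the equator.

Fix $r_0=1/Q$ so that the discs of radius $2r_0$ about the singular points are disjoint, and those about finite points miss the equator. We also require each antisaddle to have a quadratic Lyapunov function, with constants bounded by $Q$, on an ellipse containing its disc of radius $2r_0$. From now on *the discs* have radius $r_0$, and $U$ is the complement of their interiors.

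At a saddle, diagonalize the linear part. The power series of the separatrices have divisors $j\lambda_++|\lambda_-|$ and $j|\lambda_-|+\lambda_+$, both at least $j/Q$. By majorants they converge with radius $1/Q$. Straightening the separatrices and rescaling, we get a real chart, holomorphic for $|x|,|y|<3$, in which $V$ is a positive multiple of
$$x\partial_x-y\,(\alpha+g(x,y))\,\partial_y,\qquad |g|\le\tfrac{\beta}{100}(|x|+|y|),\quad \beta=\min(1,\alpha).$$
The chart and its inverse have derivatives at most $Q$, and the chart lies within $r_0/2$ of the saddle. At an equatorial saddle the equator is an axis.

The *box* of the saddle is $|x|,|y|\le1$. In each of its quadrants, or *sectors*, we choose signs so that $x,y\ge0$. The *gate* of the sector is $\{y=1,\ 0<x\le1\}$. There are at most $7n^2$ gates in the upper hemisphere. An orbit that enters a gate at $x=e^{-\xi}$ leaves through $x=1$ at height $u=e^{-\Phi(\xi)}$.

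**Lemma 5.** *The function $\Phi$ extends holomorphically to $\operatorname{Re}\xi>0$, $|\operatorname{Im}\xi|<e^{\beta\operatorname{Re}\xi/2}$, and there $|\Phi(\xi)-\alpha\xi|\le1$. For real $\xi$ we have $\alpha/2\le\Phi'(\xi)\le2\alpha$.*

*Proof.* Put $x=e^{-s}$ and $y=e^{-t}$, so that $dt/ds=-(\alpha+g)$. For $\xi=a+ib$, move $s$ along the broken line with vertices $\xi,\ a/2+ib,\ a/2,\ 0$, starting from $t=0$. As long as
$$|t+\alpha s-\alpha\xi|\le1, \tag{1}$$
the horizontal parts contribute at most $\frac\beta{100}(1+e/\alpha)$ to $\int|g|\,|ds|$, and the vertical part at most $\frac{4\beta}{100}$. So (1) persists to the end. For real $\xi$ the variational equation gives
$$\Phi'(\xi)=(\alpha+g(e^{-\xi},1))\exp\Big(-\int_0^\xi y\,g_y\,ds\Big),$$
and the integral has modulus below $1/10$. ∎

We use Dulac's classical expansion ([Du], [Ro, Ch. 5], [IY, §24]) only qualitatively. As $\xi\to+\infty$,
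$$\Phi(\xi)-\alpha\xi\sim\sum_{\nu\in\mathbb Z_{\ge0}+\alpha\mathbb Z_{\ge0}}p_\nu(\xi)e^{-\nu\xi},\qquad\deg p_\nu\le\nu, \tag{2}$$
and the expansion may be differentiated termwise. The degree bound comes from the formal normal form. In it the Dulac series is $x^\alpha$ for irrational $\alpha$, and $x^\alpha\big(1+\sum_j x^{jp}q_j(\log x)\big)$ with $\deg q_j\le j$ for $\alpha=p/q$. Other coordinates compose this series with power series.

A *section* is one of the following transversals:

- a prolonged side of a box, $\{y=\pm1,|x|<2\}$ or $\{x=\pm1,|y|<2\}$;
- a *normal section*, that is, a geodesic segment of a fixed length $1/Q$, centered at a point of $U$ and orthogonal to $V$ there.

Normal sections miss the boxes. Every section meets $V$ at an angle at least $1/Q$, and an orbit needs length at least $1/Q$ to return to it. The arcs we use start and end well inside their sections.

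### 2.2. Turns

Let $y$ be a point of the open upper hemisphere lying on a gate or on a normal section, and let $\Gamma$ be that section (for a gate, the prolonged side). The *turn* of $y$ is its orbit up to, but not including, its first return $P(y)$ to $\Gamma$, if there is one. Turns of distinct points of $\Gamma$ are disjoint. A turn together with the segment $[y,P(y)]$ forms a Jordan curve, its *loop*.

The *direction* of a gate of an equatorial saddle is the sense in which $V$ runs along the piece of the equator that bounds the sector. Each equatorial saddle has one gate of each direction.

**Lemma 6.**

(a) *A turn meets any transversal arc disjoint from $\Gamma$ at most once. Its length is at most $Cn$.*

(b) *Its loop surrounds a finite antisaddle.*

(c) *All equatorial gates that it crosses have the same direction.*

*Proof.* (a) Two consecutive intersections would give a Bendixson curve that misses $\Gamma$ and separates $y$ from $P(y)$, which is impossible. A generic great circle has at most $2n+4$ tangencies with $V$. These and its intersections with $\Gamma$ cut it into arcs that are each met at most once. Crofton's formula then bounds the length.

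(b) The index of $V$ along the loop is $1$.

(c) In an equatorial sector, the open region between the turn and the axes misses the loop and abuts the equator. So it lies outside the loop. This region is on the right of the turn for one direction and on the left for the other. ∎

### 2.3. Complex extension of holonomy maps

We measure regions by $d\mathrm{Area}/|V|^2$ and call this their *mass*. Consider an orbit arc $\gamma$ of length at least $1/Q$, going from a point $y$ of a section to a section. Let $h$ be its holonomy map. Let $\rho(z)|dz|$ be the mass swept by the arcs that start between $z$ and $z+dz$.

**Lemma 7.** *Let $Q_1=(n/\varepsilon)^C$ with $C$ large, and put $w=w(y)=1/(Q_1\rho(y))$. Then $h$ is holomorphic for $|z-y|\le w$, and there*
$$|h'(z)/h'(y)-1|\le1/10 .$$
*For real $z$ in this disc, $|\rho(z)-\rho(y)|\le\rho(y)/10$. The arc from $z$ passes each point $p\in\gamma$ at distance at most $Q|V(p)|/Q_1$, with $Q$ independent of $Q_1$.*

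*The estimate for $h$ also holds for the holonomy to any intermediate section. The part of $\rho$ accumulated before that section changes by at most $\rho(y)/10$.*

*Proof.* Let $r(p)=|V(p)|/(Cn^2)$. In a local chart, $|V-V(p)|\le|V(p)|/10$ on the complex ball of radius $r(p)$ about $p$.

Choose points $p_j$ along $\gamma$, including its ends, with spacing comparable to $r_j/100$, where $r_j=r(p_j)$. Draw the normal geodesic at each $p_j$. By rescaling and Cauchy's estimate, the holonomy $h_j$ from one normal to the next satisfies
$$|\log(h_j'(z)/h_j'(0))|\le C|z|/r_j\qquad(|z|\le cr_j).$$
The holonomy between a section and an adjacent normal satisfies the same estimate with $Q$ in place of $C$ and $1/c$.

Let $E_j$ be the modulus of the derivative at $y$ of the holonomy to the $j$-th normal. The $j$-th piece of $\gamma$ contributes to $\rho(y)$ an amount comparable to $E_jr_j/|V(p_j)|^2$. Hence
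$$\sum_jE_j/r_j\le Q\rho(y).$$
By induction on $j$, the image of the disc $|z-y|\le w$ on the $j$-th normal has radius at most $2E_jw$. Indeed, the logarithmic distortion accumulated so far is at most $Qw\sum_jE_j/r_j\le Q/Q_1$. The same bound controls the relative change of each contribution to $\rho$. All the assertions follow. ∎

We fix $Q_1$ so large that these distances are negligible on the scale of the boxes and sections. Then the arcs from the real diameter of the disc pass each saddle on the same side as $\gamma$. In particular $w(y)\le y$ for a turn that starts in a gate.

Suppose that the points of an interval have turns depending continuously on the point. The *mass of the interval* is $\int\rho$, which equals the mass of the union of these turns.

The total mass outside the boxes and the antisaddle discs is at most $Q$. In a sector, the mass element is at most $Qe^{-|s-t|}\,ds\,dt$. So by (1), orbits whose entrance coordinates $\xi$ fill an interval of length $\Delta$ sweep in that sector a mass of at most
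$$Q(1+\Delta). \tag{3}$$

### 2.4. Flat points

**Definition 8.** A point $y$ is *$k$-flat* if it has a turn and $|P(z)-z|\le e^{-k}w(y)$ for all complex $z$ with $|z-y|\le w(y)/2$.

**Lemma 9.** *There is $k_0=Q$ such that the following holds for $k\ge k_0$. In (a)–(c), let $y$ be $k$-flat.*

(a) *We have $|P'(y)-1|\le1/10$, and every real $y'$ with $|y'-y|\le w(y)/4$ is $ck$-flat.*

(b) *A point $y'$ at which the turn of $y$ crosses a gate or a normal section is $ck$-flat.*

(c) *The turn of $y$ misses the closed antisaddle discs.*

(d) *If an interval of mass at most $1/(8Q_1)$ contains at least $3k$ fixed points of $P$, each of them is $k$-flat.*

*Proof.* Recall that the successive intersections of an orbit with a transversal are monotone.

(a) The first claim is Cauchy's estimate. The continued value $P(y')$ is the first return of $y'$. Indeed, an earlier return would lie between $y'$ and $P(y')$, and by Lemma 7 the point $y$ would then return earlier too.

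Lemma 7 gives $w(y)/2\le w(y')\le2w(y)$, and $|P-\mathrm{id}|\le Cw(y')$ on the disc of radius $w(y')$ about $y'$. On the concentric disc of radius $w(y')/8$ we have $|P-\mathrm{id}|\le2e^{-k}w(y')$. Apply the three circles theorem.

(b) Let $h$ be the holonomy from $y$ to $y'$. The orbit has no point strictly between $y$ and $P(y)$, hence none strictly between $h(y)$ and $hP(y)$. So $hPh^{-1}$ is the first return map near $y'$.

The turn of $y'$ consists of the end of the turn of $y$ and the beginning of the turn of $P(y)$. By Lemma 7, $w(y')$ is therefore comparable to $|h'(y)|\,w(y)$, with absolute constants. We conclude as in (a).

(c) Suppose that the turn meets the disc of a sink; the case of a source is symmetric. Then it ends well inside the Lyapunov ellipse. Its initial point is within $Qe^{-k}$ of its end, so the whole turn lies in the ellipse. The Lyapunov function drops by at least $1/Q$ along the turn. This is impossible for $k\ge k_0$.

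(d) Let $y$ be one of the fixed points. The interval lies within $w/4$ of $y$. Since $P'=1$ somewhere in it, $|P-\mathrm{id}|\le4w$ on the disc of radius $w$. Dividing by a Blaschke product gives $|P-\mathrm{id}|\le4w(2/3)^{3k}$ on the disc of radius $w/2$. ∎

## 3. Upper estimate of the mass

### 3.1. The exceptional case

The *exceptional case* is the one in which $n$ is even and all singular points on the equator are saddles. Let $\ell\le2n+2$ be their number. For each of the two directions, fix one equatorial gate $\Sigma$ of that direction.

Suppose that the turn of $x\in\Sigma$ crosses all $\ell$ equatorial gates of this direction. Let $x_1=x,\dots,x_\ell$ be its successive entrance coordinates in them, and $u_1,\dots,u_\ell$ its exit coordinates. Put $x_{\ell+1}=P(x)$. The arc from $u_i$ to $x_{i+1}$ is the $i$-th *connection*. Let $h_i$ be its holonomy and $w_i$ its radius from Lemma 7.

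We call $x$ *deep* if
$$\tfrac12\le P(x)/x\le2,\qquad u_i\le w_i/100,\qquad |h_i(0)|\le x_{i+1}/100\qquad(1\le i\le\ell). \tag{4}$$
For a deep point $x_{i+1}\le2|h_i(u_i)-h_i(0)|$. So all the $x_i$ are less than $1/4$, by Lemma 7.

**Lemma 10 (First Main Lemma).** *In the exceptional case each of the two gates $\Sigma$ contains an interval $(x_{\rm out},x_{\rm in})\subset(0,1/4)$, possibly empty, with the following properties.*

(a) *The deep points outside it are covered by two intervals of the form $[x,e^\Lambda x]$.*

(b) *If $k\ge1$ and more than $(\Lambda k)^{Cn}$ closed orbits cross it, then one of its nonzero endpoints is $k$-flat.*

The proof is postponed to Section 5. We call this interval the *core*, and $(x_{\rm out},x_{\rm in}/2)$ the *reduced core*. Outside the exceptional case there are no cores.

### 3.2. Bands

A *band* is a compact interval $I$ of a gate or a normal section, lying in the open upper hemisphere, together with a set $Z\subset I$ of one of two kinds:

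- **(F)** $Z=I$, and all points of $I$ are $k_0$-flat.
- **(C)** $Z$ is finite and contains the ends of $I$. The orbits through $Z$ are closed and surround the same singular points.

In both cases all points of $I$ have turns. These turns vary continuously and miss the antisaddle discs. In case (C) this follows from the Poincaré–Bendixson theorem, because $I$ crosses an invariant annulus without singular points. In both cases also
$$\tfrac12\le\frac{P(b)-P(a)}{b-a}\le2\qquad(a,b\in Z,\ a\ne b). \tag{5}$$

**Lemma 11 (Second Main Lemma).** *In any band, the points of $Z$ whose turns miss the reduced cores can be covered by $\Lambda/\sigma$ subintervals of $I$, each of mass at most $1$.*

### 3.3. Proof of the Second Main Lemma

**Step 1: widths.** The end $x=1$ of each gate lies on at most one turn. After cutting $I$ at no more than $7n^2$ points, we may assume that all turns pass the same gates in the same order.

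Number these passages $1,\dots,m$. Let $\alpha_i$ be the ratio of the $i$-th saddle, and let $x_i=e^{-\xi_i}$ and $u_i$ be the entrance and exit coordinates. Each $\xi_i$ is a monotone function on $I$. By Lemma 6, counting the passages at each saddle turns every nonempty set of indices into a weight.

We read the indices cyclically. For closed orbits this is exact. In case (F), the turn of $y$ is preceded and followed by the turns of $P^{\mp1}(y)$. By Lemma 7, their coordinates $x_i,u_i$ differ from those of $y$ by factors $1+O(e^{-k_0})$, and the interval between $y$ and $P^{\pm1}(y)$ has mass $O(e^{-k_0}/Q_1)$. These errors are absorbed in the estimates below.

For distinct $a,b\in Z$ put
$$W_i=|x_i(a)-x_i(b)|,\qquad W_i'=|u_i(a)-u_i(b)|,$$
$$\bar\xi_i=\min(\xi_i(a),\xi_i(b)),\qquad \Delta_i(a,b)=|\xi_i(a)-\xi_i(b)| .$$
A turn has length at most $Cn$, so it spends time at most $Q$ outside the boxes. The holonomies between consecutive passages therefore have derivatives $e^{O(Q)}$. Together with (5), this gives, cyclically,
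$$\log W_{i+1}=\log W_i'+O(Q).$$
We have $W_i=e^{-\bar\xi_i}(1-e^{-\Delta_i})$, and there is a similar formula for $W_i'$. Lemma 5 then gives
$$\log W_i'=\log W_i-(\alpha_i-1)\bar\xi_i+O(Q).$$
If $\Delta_i\ge1$, then $\log W_i=-\bar\xi_i+O(1)$. So whenever $\Delta_i,\Delta_j\ge1$,
$$\bar\xi_j=\alpha_i\bar\xi_i+\sum_{i<l<j}(\alpha_l-1)\bar\xi_l+O(Q). \tag{6}$$
The sum runs cyclically, and for $j=i$ it runs over all the other indices.

**Step 2: groups.** Let $a_0=\min Z$. For $b\in Z$ let
$$S^-(b)=\{i:\ \xi_i(a_0)-\xi_i(b)\ge1\}.$$
This set grows with $b$. Suppose that it takes the same value $S^-$ at $a$ and at $b$.

Subtract the relations (6) for the pairs $(a_0,a)$ and $(a_0,b)$. An increasing function $\xi_l$ contributes the same term to both. A decreasing one with $l\notin S^-$ has $\Delta_l(a,b)\le1$. Hence, for cyclically consecutive elements $i,j$ of $S^-$,
$$\Delta_j(a,b)=\alpha_i\Delta_i(a,b)+O(Q). \tag{7}$$
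Using $\max Z$ in place of $a_0$, we treat the increasing functions in the same way and obtain a set $S^+$.

Thus $Z$ splits into at most $2m+1$ consecutive *groups*, on each of which $S^-$ and $S^+$ are constant. In case (F) we replace each group by its closure. For $a,b$ in one group, (7) holds in each of $S^\pm$, and $\Delta_l\le1$ for all other indices $l$.

Going once around $S=S^\pm$ with (7), we get
$$\Big|1-\prod_{j\in S}\alpha_j\Big|\,\Delta_i\le\Lambda\qquad(i\in S).$$
If the weight of $S$ is nontrivial, it follows that $\Delta_i\le\Lambda/\sigma$.

Let $S_0$ be the union of those sets $S^\pm$ whose weights are trivial. By (3), the turns from the convex hull of a group sweep a mass of at most $\Lambda/\sigma$ outside the passages in $S_0$. We cut each group into $\Lambda/\sigma$ *parts*, so that for each part this mass is at most $c_0/Q_1$. Here $c_0$ is a small absolute constant.

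Fix a large $Q_2$. By (7) there is $\Lambda_2$ with the following property: if one $\Delta_i$ with $i\in S^\pm$ exceeds $\Lambda_2$, then all $\Delta_j$ with $j$ in the same set exceed $Q_2$.

If $\Delta_i\le\Lambda_2$ on a part for all $i\in S_0$, its hull has mass at most $\Lambda$, and this part is done. It remains to treat a part that contains points $a,b$ with
$$\xi_i(b)-\xi_i(a)\ge Q_2\quad\text{for all } i\in S, \tag{8}$$
where $S$ is one of $S^\pm$ and has trivial weight.

**Step 3: $S$ contains every singular point of the equator.** Let $i\in S$. Suppose first that the equator is the unstable separatrix of the $i$-th saddle.

By (8), $u_i(b)$ is so small that the orbit of $b$ follows the equator to the next singular point. That point is a saddle, since antisaddle discs are avoided. So it gives the next passage $j$, and $x_j(b)\le e^Qu_i(b)$. On the other hand, for $Q_2$ large,
$$W_j\ge e^{-Q}W_i'\ge e^{-Q}u_i(a)/2>2x_j(b).$$
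Hence $x_j(a)>3x_j(b)$. Thus $\xi_j$ moves in the same direction as $\xi_i$, and by more than $1$. This means that $j\in S$.

If the equator is the stable separatrix, the same argument in reversed time puts the preceding passage in $S$.

All gates of $S$ have one direction. We have shown that if an arc of the equator with this direction has one end in $S$, then it has both ends in $S$. The set $S$ is antipodally symmetric, and for even $n$ the antipodal map exchanges the two directions. So $S$ contains both neighbors of each of its points.

We are therefore in the exceptional case, and $S=S_0$ consists of all $\ell$ gates of one direction.

**Step 4: deep points.** We claim that under (8) the turn of $a$ crosses $\Sigma$ at a deep point.

The first condition in (4) holds because this point is fixed or, by Lemma 9(b), flat.

The $i$-th connections starting in $[u_i(b),u_i(a)]$ sweep a mass of at most $2c_0/Q_1$. By Lemma 7, this interval has length at most $4c_0w_i$. Since $u_i(b)\le u_i(a)/2$, we get $u_i(a)\le8c_0w_i$. This is the second condition.

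Finally, with $h_i'$ evaluated at $u_i(a)$,
$$|h_i(0)|\le x_{i+1}(b)+2|h_i'|\,u_i(b),\qquad |h_i'|\,u_i(a)\le4x_{i+1}(a).$$
By (8), these give the third condition, and the claim follows.

Now take for $b$ the point of the part whose turn crosses $\Sigma$ at the smallest $x$, say $x_b$. Any other point of the part crosses $\Sigma$ either in $[x_b,e^{\Lambda_2}x_b]$ or at a deep point. By Lemma 10(a), the points whose turns miss the reduced core form at most three sets, on each of which $\log x$ varies by at most $\Lambda$. By (7) and (3), the hull of each set has mass at most $\Lambda$. This proves the lemma. ∎

## 4. The lower estimate of the displacement

### 4.1. Spreading of flatness

**Lemma 12.** *There is $k_1=\exp(\Lambda/\sigma)$ such that none of the following points is $k_1$-flat:*

(i) *the endpoint $x_{\rm out}$ of a nonempty core, if $x_{\rm out}>0$;*

(ii) *the endpoint $x_{\rm in}$ of a nonempty core;*

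(iii) *a point of a normal section whose orbit is closed and misses the cores.*

*Proof.* Start at a $k$-flat point and move along its section by steps of length $w/4$. Each step has mass at least $1/(8Q_1)$, and by Lemma 9(a) it multiplies the flatness by $c$. While the flatness stays above $k_0$, the interval covered is a band of type (F).

As long as the turns miss the reduced cores, Lemma 11 allows at most $\Lambda/\sigma$ steps. So for $k\ge\exp(\Lambda/\sigma)$, flatness spreads along any such segment, and is reduced by a factor of at most $\exp(\Lambda/\sigma)$.

The same holds along any path of length at most $Q$ that lies in $U$ and in the open upper hemisphere. To see this, cut the path into $Q$ pieces, each contained in a flow box of the normal section at its initial point. Project a piece to that section along the flow. Spread flatness along the section to the projection of the endpoint of the piece. Then move to the normal section at that endpoint by Lemma 9(b), after replacing the point by its preimage under $P$ if the move is backward in time. Only orbits that meet the path are used.

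Any two points of $U$ in the open upper hemisphere are joined by such a path. By Lemma 9(c), flatness $k_0$ cannot reach the boundary of an antisaddle disc.

(i) Move from $x_{\rm out}$ along $\Sigma$ towards $0$. Since $w(x)\le x$, the steps never leave $\Sigma$. The turns miss the core of $\Sigma$, and they miss the other core by Lemma 6(c). So more than $\Lambda/\sigma$ steps are possible, a contradiction.

(ii) Let $J$ be the loop of $x_{\rm in}$. By Lemmas 6(b) and 9(c), it surrounds the disc of a finite antisaddle. Join a point of $J\cap U$ to the boundary of this disc by a path as above. Keep only the portion after its last visit to $J$. The initial point of this portion is flat by Lemma 9(b).

An orbit can leave the closed region bounded by $J$ only through the segment $[x_{\rm in},P(x_{\rm in})]\subset\Sigma$. The points of $\Sigma$ with $x<x_{\rm in}/2$ lie outside $J$, as in the proof of Lemma 6(c). So do the equatorial gates of the other direction. A turn crosses $\Sigma$ at most once, and if it does so it crosses no gate of the other direction.

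Hence all turns met along the path miss the reduced cores. Flatness reaches the antisaddle disc, a contradiction.

(iii) The closed orbit meets $U$. From such a point, spread flatness along a path to the disc of a finite antisaddle. The turns vary continuously. Either we reach the disc, or there is a first turn that meets the closure of a core. In the second case the turn passes through a nonzero endpoint of that core, which is then flat by Lemma 9(b). For $k_1$ large enough this contradicts (i) or (ii). ∎

### 4.2. The final estimate

Every closed orbit meets $U$. So it crosses one of $Q$ fixed normal sections.

The sets of singular points surrounded by closed orbits are pairwise nested or disjoint. There are therefore at most $2n^2$ such sets. Consequently any finite collection of closed orbits splits into at most $Q$ classes, each of which gives a band of type (C).

By Lemma 11, the orbits of a class that miss the cores cross the section in $\Lambda/\sigma$ intervals of mass at most $1/(8Q_1)$. By Lemmas 9(d) and 12(iii), each such interval carries fewer than $3k_1$ of them.

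By Lemmas 10(b) and 12(i),(ii), at most $(\Lambda k_1)^{Cn}$ closed orbits cross each of the two cores. The total number of closed orbits is thus at most
$$3k_1\,Q\Lambda/\sigma+2(\Lambda k_1)^{Cn}\le\exp(\Lambda/\sigma).$$
This proves Theorem 3, subject to Lemma 10.

## 5. Limit cycles near the equator

### 5.1. Zeros of functions with Dulac expansions

Let $B\ge2$ and $\mu_1,\dots,\mu_\ell\in[1/B,B]$. Let $G$ be the set of combinations of the $\mu_i$ with nonnegative integer coefficients. Let $\mathcal A$ be the algebra of germs at $+\infty$ that have a termwise differentiable asymptotic expansion
$$\sum_{\nu\in G}p_\nu(\zeta)e^{-\nu\zeta},\qquad\deg p_\nu\le B\nu .$$
Put $\Omega=\{\operatorname{Re}\zeta>0,\ |\operatorname{Im}\zeta|<(\operatorname{Re}\zeta)^4\}$, and let $\Omega'$ be its $2$-neighborhood.

**Lemma 13.** *Let $F(\zeta,t)=\sum_aF_a(\zeta)t^a$ be holomorphic on $\Omega'\times\{|t_i|\le1\}$ and real for real arguments. Assume that $|F|\le1$ and that all $F_a$ belong to $\mathcal A$. For $20<L\le\infty$ and real $b_i$ with $|b_i|\le1/2$, put*
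$$f(\zeta)=F\big(\zeta,\ b_1e^{\mu_1(\zeta-L)},\dots,b_\ell e^{\mu_\ell(\zeta-L)}\big),\qquad\operatorname{Re}\zeta\le L,$$
*where $t=0$ if $L=\infty$.*

*If $K\ge8$ and $f$ has more than $(BK)^{C\ell}$ zeros in $[10,L-10]$, then $|f|\le e^{-K/4}$ on the disc $|\zeta-10|\le1$ or, for finite $L$, on the disc $|\zeta-L+10|\le1$.*

*Proof.* We write $R$ for quantities of the form $(BK)^{C\ell}$.

**Step 1: an approximate differential equation.** Consider the operator
$$\mathcal P(\partial)=\prod_{\nu,\nu'\in G\cap[0,K)}(\partial+\nu-\nu')^{\lceil BK\rceil}.$$
Its order $D$ is at most $R$. Its roots are real and lie in $[-K,K]$. Put $d=\min(\operatorname{Re}\zeta,L-\operatorname{Re}\zeta)$. We claim that
$$|\mathcal P(\partial)f(\zeta)|\le e^{R-Kd/2}\qquad(d\ge100,\ |\operatorname{Im}\zeta|\le d^2). \tag{9}$$

Write $f=\sum_aF_a\,b^ae^{(a\cdot\mu)(\zeta-L)}$, and note that $|F_a|\le1$. The terms with $a\cdot\mu\ge K$ sum to at most $2^\ell e^{-K(L-\operatorname{Re}\zeta)}$. By Cauchy's estimate their sum satisfies (9).

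For $a\cdot\mu<K$, let $g=\mathcal P(\partial+a\cdot\mu)F_a$. Then $|g|\le e^R$ on $\overline\Omega$. The operator kills all terms with $\nu<K$ in the expansion of $F_a$, so $g=O(e^{-(K-1)\zeta})$ on the real axis.

The function $\varphi=\zeta-2\zeta^{1/4}$ has $\operatorname{Re}\varphi\le0$ on $\partial\Omega$. Thus $ge^{(K-1)\varphi}$ is at most $e^R$ on $\partial\Omega$, is bounded on the real axis, and grows at most exponentially. Each half of $\Omega$ lies in a quadrant. By the Phragmén–Lindelöf principle this function is bounded in $\Omega$, and hence it is at most $e^R$ there.

In the range of (9) we have $\operatorname{Re}\varphi\ge\frac23\operatorname{Re}\zeta$, so $|g|\le e^{R-Kd/2}$. Summing over $a$ proves (9).

At least half of the zeros lie in one half of $[10,L-10]$. On that half use the coordinate $z=\zeta$ or $z=L-\zeta$, so that $d=\operatorname{Re}z$. (If $L=\infty$, take $z=\zeta$.) In this coordinate $\mathcal P=\pm\prod_{j=1}^D(\partial_z+\nu_j)$, with real $\nu_j$ and $|\nu_j|\le K$. We fix a sufficiently large $d_0=R$.

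**Step 2: zeros with $z\ge d_0$.** Choose $K'\in[K/4,K/4+1]$ at distance at least $1/(2D+2)$ from all the $\nu_j$, and put $\psi=e^{-K'z}$. By (9), $|\mathcal Pf|<|\mathcal P\psi|$ on $[d_0,L/2]$. By Rolle's theorem, each of $f\pm\psi$ has at most $D$ zeros there. So the set $\{|f|<\psi\}$ has at most $2D+1$ components.

Suppose that $f$ has more than $D(2D+1)$ zeros in $[d_0,L/2]$. Then some component contains more than $D$ of them. Put $g_0=f$ and $g_j=(\partial_z+\nu_j)g_{j-1}$. We claim that there is an interval $J$ of length at most $1$ in which each $g_j$ with $j<D$ is at most $e^R\max_J\psi$ in modulus at some point.

If the component has length at most $1$, take it for $J$. Every $g_j$ with $j<D$ vanishes in it, by Rolle's theorem.

Otherwise take for $J$ a unit interval inside the component. By induction on $j$, every subinterval of length $3^{j-D}$ contains a point where
$$|g_j|\le(2\cdot3^De^{2K})^j\max_J\psi .$$
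For the inductive step, apply the mean value theorem to $e^{\nu_jz}g_{j-1}$ between such points in the two outer thirds. The claim follows.

Now integrate the equations $g_{j-1}'+\nu_jg_{j-1}=g_j$ over $J$, starting from the bound (9) for $g_D$. This gives $|g_j(d)|\le e^{R-K'd}$ for all $j$ and all $d\in J$.

Fix $d\in J$, and integrate the same equations along the segment $\operatorname{Re}z=d$, $|\operatorname{Im}z|\le d^2$. The $\nu_j$ are real, so the integrating factors have modulus one. On this segment we obtain
$$|f|\le e^R(2d^2)^De^{-K'd}\le e^{-Kd/8}.$$

Apply the maximum principle to $f\exp\big(\frac K8(z-2z^{1/2})\big)$ in the domain $0<\operatorname{Re}z<d$, $|\operatorname{Im}z|<(\operatorname{Re}z)^2$. On its curved sides $\operatorname{Re}(z-2z^{1/2})\le0$, so the function has modulus at most $1$ on the whole boundary. On the disc $|z-10|\le1$ we have $\operatorname{Re}(z-2z^{1/2})\ge2$. Hence $|f|\le e^{-K/4}$ there.

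**Step 3: zeros with $z\le d_0$.** Let $d_1=\min(d_0,L/2)$ and $r=3d_1/2$. The function $f$ is defined and bounded by $1$ in the sector $|\arg z|<\pi/4$, $|z|<r$. The map
$$z\mapsto\frac{(z/r)^2}{1-(z/r)^4}$$
sends this sector onto the right half-plane. It sends $[10,d_1]$ and the disc $|z-10|\le1$ to points of modulus at most $C$ and real part at least $c/d_0^2$.

So each zero in $[10,d_1]$ gives a Blaschke factor of modulus at most $1-c/d_0^4$ on that disc. If there are $CKd_0^4$ such zeros, then again $|f|\le e^{-K/4}$ there. ∎

### 5.2. Proof of the First Main Lemma

If $\Sigma$ has no deep points, take the core to be empty. Otherwise let $x^-$ and $x^+$ be the infimum and supremum of the deep points. Fix a deep point $x^*>x^+/2$. We mark its coordinates by a star, and $h_i$ now denotes the holonomy of its $i$-th connection.

By (4) and Lemma 7, for $|u|\le u_i^*$ we have
$$h_i(u)=s_i+c_iu\,(1+\eta_i(u)),\qquad c_i>0,\quad|\eta_i|\le1/10 .$$

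**One formula describes all deep turns with $x\le x^*$.** The $i$-th connection of $x^*$ meets the prolonged sides that contain the $\ell$ gates only at its end. The arcs from $0\le u\le u_i^*$ follow it closely. So, before they end, they can meet these sides only where $|x|>3/2$.

Let $x\le x^*$ be deep. Its turn crosses each of these sides once, at a positive coordinate less than $1/4$, and it returns at such a coordinate. By induction on $i$ we get $u_i\le u_i^*$, and the $i$-th connection of $x$ is one of the arcs just described. Hence $x_{i+1}=h_i(u_i)$. In logarithmic coordinates,
$$\xi_{i+1}=\Phi_i(\xi_i)-\log c_i-\log\Big(1+\eta_i(u_i)+\frac{s_i}{c_iu_i}\Big),\qquad u_i=e^{-\Phi_i(\xi_i)}. \tag{10}$$

Conversely, suppose that $0<x\le x^*$ and that (10) produces real $\xi_i\ge\xi_i^*$. Then it describes the orbit of $x$. By monotonicity of returns, $e^{-\xi_{\ell+1}}$ is its first return.

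**The splittings $s_i$ are small.** Put $\xi_1=\xi_1^*+\zeta$ and $\mu_i=\alpha_1\cdots\alpha_i$. Then $\mu_\ell=1$, and $\mu_i\in[1/B,B]$ with $B\le\Lambda$.

As long as Lemma 5 applies, $|u_i|\le u_i^*$ and $|s_i/(c_iu_i)|\le1/10$, induction in (10) gives
$$|\Phi_i(\xi_i)-\Phi_i(\xi_i^*)-\mu_i\zeta|\le E,\qquad|\xi_{i+1}-\xi_{i+1}^*-\mu_i\zeta|\le E, \tag{11}$$
with a fixed $E\le\Lambda$. Indeed, each step multiplies the error by $\alpha_i$ and adds at most $3$.

At a deep point $|s_i|\le c_iu_i/50$, so (11) applies. Let deep points tend to $x^-$. With $L_0=\log(x^*/x^-)\le\infty$, we obtain
$$|s_i|\le c_iu_i^*\,e^{-\mu_iL_0+E}/50 . \tag{12}$$

**The function $F$.** In (10), replace $s_i$ by
$$t_i\,c_iu_i^*\,e^{-\mu_i\zeta-E}/10,\qquad |t_i|\le1 .$$
Let $\zeta\in T+\Omega'$, where $T\le\Lambda$ is sufficiently large. Then (11) holds by induction on $i$. Indeed, (11) keeps $\xi_i$ in the exponentially wide domain of Lemma 5, and it gives $|u_i|\le u_i^*$ and $|s_i/(c_iu_i)|\le1/10$.

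Since $\mu_\ell=1$ and $|\xi^*_{\ell+1}-\xi^*_1|\le\log2$, the function
$$F(\zeta-T,t)=\frac{\xi_{\ell+1}-\xi_1}{E+1}$$
is holomorphic and bounded by $1$ on $\Omega'\times\{|t_i|\le1\}$.

Its Taylor coefficients in $t$ lie in $\mathcal A$. To see this, put $\mu_0=1$ and suppose that $\xi_i-\mu_{i-1}\zeta\in\mathcal A[[t]]$. Substitution in (2) produces exponents in $\mathbb Z_{\ge0}\mu_{i-1}+\mathbb Z_{\ge0}\mu_i\subset G$, with degrees at most $B$ times the exponents. So $\Phi_i(\xi_i)-\mu_i\zeta\in\mathcal A[[t]]$. Then $u_i$ and $s_i/(c_iu_i)$ belong to $\mathcal A[[t]]$ as well. By (10), so does $\xi_{i+1}-\mu_i\zeta$.

Put $L=L_0-2T$, and from now on let $\zeta$ denote the shifted variable, so that $x=x^*e^{-T-\zeta}$. By (12), for $T$ large the true values of the $s_i$ correspond to $t_i=b_ie^{\mu_i(\zeta-L)}$ with real $|b_i|\le1/2$. For $0\le\zeta\le L$, the function $f$ of Lemma 13 is therefore
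$$f(\zeta)=-\frac{\log(P(x)/x)}{E+1}.$$

**The core.** Define the core by $10<\zeta<L-10$. It is empty if $L\le20$. Property (a) holds by construction.

Closed orbits that cross the core give distinct zeros of $f$. Suppose that there are more than $(BK)^{C\ell}$ of them, where $K\ge\Lambda$. By Lemma 13, one nonzero endpoint $x_0$ of the core satisfies
$$|P(x)-x|\le\Lambda e^{-K/4}x_0\qquad\text{for complex }x\text{ with }|x-x_0|\le x_0/2 .$$

It remains to compare $x_0$ with $w(x_0)$. We know that $w(x_0)\le x_0$. The interval $[x_0/2,x_0]$ has mass at most $\Lambda$: the equatorial passages are bounded by (3) and (11), and the connections by Lemma 7. Each step of length $w$ has mass at least $1/(2Q_1)$ and at most doubles $w$. Hence $w(x_0)\ge e^{-\Lambda}x_0$.

So $x_0$ is $(K/4-\Lambda)$-flat. Taking $K=4(k+\Lambda)$ proves (b). This completes the proofs of Lemma 10 and Theorem 3. ∎

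## 6. The appendix

Here we prove Corollary 4.

Let $\mathcal U$ be the Zariski open set of complex fields of degree $n$ with $n^2$ simple finite singular points and $n+1$ distinct singular points at infinity. All these points are nondegenerate. At each of them let $\beta_j$ be minus the ratio of the eigenvalues. Consider the relations
$$\prod_j\beta_j^{e_j}=1,\qquad e_j\in\mathbb Z,\quad|e_j|\le2,\quad e\ne0. \tag{13}$$
For a real field in $\mathcal U$, an antisaddle of zero trace gives such a relation. So does a resonance with a nontrivial weight.

The fields that satisfy some relation (13) form a Zariski closed cone in $\mathcal U$, defined over $\mathbb Q$. We show that it is proper. If it were not, one relation would hold identically on a ball, and would persist under analytic continuation.

Suppose first that $e_j\ne0$ for some finite point. There is a field in $\mathcal U$ at which exactly one finite singular point has a double eigenvalue. For instance, take
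$$\dot x=q(x),\qquad\dot y=\prod_{i=1}^n(y-a_i-b_ix),$$
where $q$ has $n$ simple roots, one of them $0$. Choose the $a_i$ distinct, with $\prod_{l\ne i}(a_i-a_l)=q'(0)$ only for $i=1$. Then choose the $b_i$ large and generic.

The pairs consisting of a field and one of its finite singular points form a vector bundle over $\mathbb C^2$, which is irreducible. So we can continue the relation to a neighborhood of this example in such a way that the $j$-th point becomes the special one.

The linear part at that point can be varied freely. Hence a small loop in the space of fields exchanges its two eigenvalues and leaves all the other ratios unchanged. It follows that $\beta_j^{2e_j}\equiv1$, which is false.

So the relation involves only points at infinity. Their Camacho–Sad indices $\lambda_j=-\beta_j^{\pm1}$ fill a dense subset of the hyperplane $\sum\lambda_j=1$. This is seen by taking for the top-degree part the field with first integral $\prod l_j^{\lambda_j}$, where the $l_j$ are distinct linear forms. No nontrivial monomial is constant on this hyperplane, so we again have a contradiction.

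Let $\mathcal R_n$ be a nonzero homogeneous integer polynomial that vanishes on this cone and on the complement of $\mathcal U$. It can be found by elimination. The first assertion of the corollary follows.

For the second, replace $\sigma$ by the semialgebraic quantity $\min\big(1,\min_e|\prod\alpha^{e}-1|\big)$, where $e$ runs over the nontrivial weights. This changes $\sigma$ by at most a constant factor. On the compact set of normalized fields with $|\mathcal R_n|\ge\tau$, the best values of $\varepsilon$ and $\sigma$ have a positive lower bound. This lower bound is a semialgebraic function of $\tau$, so it is at least $c'\tau^{N}$. Suitable $c'$ and $N$ can be computed from $n$ by quantifier elimination.

An integer field with $\mathcal R_n(v)\ne0$ has $|\mathcal R_n(v)|\ge1$. After normalization, $|\mathcal R_n|\ge(Cn^2H)^{-\deg\mathcal R_n}$. Theorem 3 now gives the bound $\exp(H^{c_n})$. ∎
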